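\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\I}{\mathcal I}
\newcommand{\D}{\mathcal D}
\newcommand{\En}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Optimal $L^2$ extension on complete K\"ahler manifolds]
{Optimal $L^2$ extension of sections from subvarieties in complete K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $L^2$ extension theorem with optimal estimate on every manifold that admits a complete K\"ahler metric. The weights may have arbitrary singularities and the subvariety need not be reduced. In particular, we answer a question of Ohsawa. We also determine the best constant for an arbitrary continuous gain, and show that the Guan--Zhou inequality characterizes the gains for which the usual optimal constant is valid.
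\end{abstract}

\maketitle

\section{Introduction and main results}

The extension theorem of Ohsawa and Takegoshi \cite{OT} is now known with optimal constant in many settings. Following the method of undetermined functions of \cite{ZGZ}, sharp versions were proved by B{\l}ocki \cite{Bl} for pseudoconvex domains and by Guan and Zhou \cite{GZ} for Stein and projective manifolds. Zhou and Zhu \cite{ZZ20} treated singular metrics on weakly pseudoconvex K\"ahler manifolds, sharpening a theorem of Demailly \cite{D16}, and in \cite{ZZ22} they removed the restrictions on the singularities. Further versions concern singular metrics on vector bundles \cite{GMY} and cohomology classes on holomorphically convex K\"ahler manifolds \cite{QZZ}.

All these theorems assume some form of pseudoconvexity. By contrast, H\"ormander's estimates hold on every \emph{complete K\"ahler manifold}, that is, on every manifold admitting a complete K\"ahler metric \cite{D82}. Weakly pseudoconvex K\"ahler manifolds belong to this class, and so do many others, such as the complement of a point in a ball of dimension at least two. In 1995 Ohsawa asked whether the extension theorem holds on bounded complete K\"ahler domains in $\mathbb C^n$; see the introduction of \cite{W}. To our knowledge, this was known only for extension from a single point, by Chen, Wu and Wang \cite{CWW} and X.~Wang \cite{W}.

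In this paper we prove the optimal extension theorem on all complete K\"ahler manifolds, and we find the best constant for every gain. We begin with the setting, which follows \cite{D16,ZZ22}.

\begin{definition}\label{d:data}
A function is quasi-psh if it is locally the sum of a smooth function and a plurisubharmonic (psh) function $\not\equiv-\infty$. For such a function $\varphi$, the ideal sheaf $\I(\varphi)$ consists of the holomorphic germs $g$ for which $|g|^2e^{-\varphi}$ is locally integrable.

Throughout, $X$ is an $n$-dimensional complex manifold, $E$ is a holomorphic vector bundle on $X$ with a smooth Hermitian metric $h_0$, and $\phi,\varphi$ are quasi-psh functions on $X$. We put
\[
\psi=\varphi-\phi,\qquad h=h_0e^{-\phi},\qquad
\Theta=\sqrt{-1}\Theta_{h_0}+\ddb\varphi .
\]
Thus $\Theta$ is the curvature of $he^{-\psi}$. Scalar forms are tacitly tensored with $\mathrm{Id}_E$, and curvature inequalities are meant in the sense of Nakano, with measure coefficients.

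Fix $\alpha_0\in(-\infty,+\infty]$ and let $I=(-\infty,\alpha_0)$. Given a continuous function $\chi:I\to[0,+\infty)$, we say that \emph{$(\mathrm C_\chi)$ holds} if there is a continuous function $\alpha:X\to[-\infty,\alpha_0)$ such that
\begin{enumerate}
\item[$(i)$] $\Theta\ge0$ on $X$,
\item[$(ii)$] $\chi(\alpha)\Theta+\ddb\psi\ge0$ on $\{\alpha>-\infty\}$,
\item[$(iii)$] $\psi\le\alpha$ almost everywhere.
\end{enumerate}
\end{definition}

\begin{definition}
Assume $(iii)$, so that $\I(\varphi)\subset\I(\phi)$. Let $f$ be a global section of
$\mathcal Q=\mathcal O(K_X\otimes E)\otimes\I(\phi)/\I(\varphi)$. An \emph{extension} of $f$ is a global section of $\mathcal O(K_X\otimes E)\otimes\I(\phi)$ that maps to $f$. Glue local holomorphic representatives of $f$ by a partition of unity to obtain a smooth section $\tilde f$, and set
\[
\|f\|_\psi^2=\sup_{K\subset\subset X}\ \liminf_{t\to-\infty}
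\int_{K\cap\{t<\psi<t+1\}}|\tilde f|^2_{\omega,h}e^{-\psi}dV_\omega .
\]
This does not depend on the Hermitian metric $\omega$. Nor does it depend on $\tilde f$, because two choices differ by an element of $L^2_{\rm loc}(e^{-\varphi})$.
\end{definition}

\begin{definition}
Let $\mathfrak H$ be the class of $H\in C^2(I)$ such that
\[
H>0,\quad H'<0,\quad H''>0,\quad HH''\le (H')^2,\quad
C_H:=-\lim_{t\to-\infty}H'(t)<+\infty .
\]
For $H\in\mathfrak H$ we write $\chi_H=-H/H'$.
\end{definition}

\begin{remark}\label{r:class}
Let $\alpha_1\ge0$, and let $R>0$ be continuous on $I$. If $\alpha_1>0$, assume that $\alpha_0$ is finite and that $R$ is positive and continuous up to $\alpha_0$. If $\alpha_1=0$, the terms containing $\alpha_1$ below are zero. Put
\begin{equation}\label{e:mH}
m(t)=\frac{\alpha_1}{R(\alpha_0)}+\int_t^{\alpha_0}\frac{ds}{R(s)},\qquad
H(t)=\frac{\alpha_1^2}{R(\alpha_0)}+\int_t^{\alpha_0}m(s)\,ds .
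\end{equation}
The class $\mathfrak R_{\alpha_0,\alpha_1}$ of \cite{ZZ20} consists of the smooth $R$ with $m(-\infty)<+\infty$ that satisfy the Guan--Zhou inequality $H<Rm^2$, decrease near $-\infty$, and are $O(e^{-t})$ there. For such $R$ we have $H\in\mathfrak H$, $H''=1/R$ and $C_H=m(-\infty)$, and $\chi_H$ is the function $\widetilde\chi$ of \cite{ZZ20}.
\end{remark}

\begin{thm}[The main theorem]\label{t:main}
Let $X$ be a complete K\"ahler manifold, let $H\in\mathfrak H$, and assume $(\mathrm C_{\chi_H})$. Then every $f\in H^0(X,\mathcal Q)$ with $\|f\|_\psi<+\infty$ has an extension $F$ such that
\[
\int_X|F|^2_{\omega,h}\,e^{-\psi}H''(\psi)\,dV_\omega\le C_H\|f\|_\psi^2 .
\]
\end{thm}

Our second theorem imposes no condition on the gain. For a constant $\alpha_1\ge0$ and a positive continuous function $R$ on $I$, define
\begin{equation}\label{e:energy}
\En(R,\alpha_1)=\inf_{u,v,\gamma}\int_{\mathbb R}R(x-\alpha_1v)\,e^{v-u}\big((\gamma')^2+u''\gamma^2\big)\,dx .
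\end{equation}
Here $u\in C^2(\mathbb R)$ and $v$ are convex functions vanishing near $-\infty$. The function $\gamma$ is Lipschitz, equals $1$ near $-\infty$, and vanishes on some $[x_1,+\infty)$ such that $x-\alpha_1v(x)<\alpha_0$ for $x\le x_1$.

\begin{thm}\label{t:best}
Let $R$ be any positive continuous function on $I$, let $\alpha_1\ge0$, and write $\En=\En(R,\alpha_1)$.
\begin{enumerate}
\item Suppose that $\En>0$, that $X$ is complete K\"ahler, and that $(\mathrm C_\chi)$ holds with $\chi\equiv\alpha_1$. Then every $f\in H^0(X,\mathcal Q)$ with $\|f\|_\psi<+\infty$ has an extension $F$ such that
\begin{equation}\label{e:est}
\int_X\frac{|F|^2_{\omega,h}}{e^\psi R(\psi)}\,dV_\omega\le\frac1\En\|f\|^2_\psi .
\end{equation}
\item No smaller constant is valid, even for discs in $\mathbb C$. If $\En=0$, no finite constant is valid.
\item In the situation of \eqref{e:mH}, suppose that $m(-\infty)<+\infty$. Then $1/\En\ge m(-\infty)$, with equality if and only if $H\le Rm^2$ on $I$.
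\end{enumerate}
\end{thm}

We next state the result for sections given on a reduced subvariety. A quasi-psh function $\psi$ has \emph{neat analytic singularities} if locally $\psi=c\log\sum|g_j|^2+u$, with $c\ge0$, finitely many holomorphic $g_j$, and $u$ smooth. It is \emph{log canonical} along $Y=V(\I(\psi))$ if $\I((1-\eps)\psi)=\mathcal O_X$ along $Y$ for all $\eps>0$. In that case Ohsawa's measure on $Y^0=Y_{\rm reg}$ is defined by
\[
\int_{Y^0}g\,dV_\omega[\psi]=\limsup_{t\to-\infty}\int_{\{t<\psi<t+1\}}ge^{-\psi}dV_\omega
\]
for $0\le g\in C_c(X)$ with $Y\cap\supp g\subset Y^0$ (see \cite{D16}).

\begin{cor}\label{c:lc}
In Theorem \ref{t:main} or Theorem \ref{t:best}$(1)$, suppose that $\psi$ is quasi-psh with neat analytic singularities and is log canonical along $Y$. Let $f$ be a holomorphic section of $K_X\otimes E$ on $Y^0$ with
$\int_{Y^0}|f|^2_{\omega,h}dV_\omega[\psi]<+\infty$. Then there is $F\in H^0(X,K_X\otimes E)$ with $F=f$ on $Y^0$ that satisfies the same estimate, with this integral in place of $\|f\|_\psi^2$.
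\end{cor}

\begin{cor}[Ohsawa's question]\label{c:Ohsawa}
Let $\Omega\subset\mathbb C^{n-k}\times\mathbb B^k$ be a complete K\"ahler domain, where $\mathbb B^k$ is the unit ball, and let $Y=\Omega\cap(\mathbb C^{n-k}\times\{0\})$. Let $\phi$ be psh on $\Omega$. Every $f\in\mathcal O(Y)$ with $\int_Y|f|^2e^{-\phi}dV<+\infty$ extends to some $F\in\mathcal O(\Omega)$ with
\[
\int_\Omega|F|^2e^{-\phi}dV\le\frac{\pi^k}{k!}\int_Y|f|^2e^{-\phi}dV .
\]
\end{cor}

\begin{remark}
The main theorem of \cite{ZZ20} is the special case of Corollary \ref{c:lc} in which $X$ is weakly pseudoconvex, $R\in\mathfrak R_{\alpha_0,\alpha_1}$, $\alpha$ is finite, and either $E$ has rank one or $h$ is smooth. (The curvature inequalities are imposed there off the analytic set $\{\psi=-\infty\}$; they extend across it since $\phi$ and $\psi$ are quasi-psh.) Likewise, Theorem \ref{t:main} contains the $L^2$ estimate of \cite[Theorem 1.2]{ZZ22}. Condition $(ii)$ with $\alpha=\psi$ appears in \cite{GMY}. We do not treat the more general singular metrics of \cite{GMY} or the cohomology classes of \cite{QZZ}.
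\end{remark}

\begin{remark}
On a complete K\"ahler manifold one has to cut off at infinity along the subvariety, and the resulting error is not square integrable against $e^{-\varphi}$. We therefore argue by duality, as Berndtsson does in \cite{B96}. We correct the test form by a resolvent of the Laplacian on $(n,2)$-forms, and we bound the error by a residue estimate in that degree. Passing to the next degree to absorb a cutoff goes back to Demailly \cite{D82}; see also \cite{W}. Our weighted bound for the resolvent is in the spirit of the bounds for canonical solutions in \cite{BC}. Only local regularization of the weights is needed.
\end{remark}

Section \ref{s:lemmas} collects auxiliary results, and Section \ref{s:key} contains two key propositions. Theorem \ref{t:main} is proved in Section \ref{s:main}, Theorem \ref{t:best} in Section \ref{s:best}, and the corollaries in Section \ref{s:cor}.

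\section{Some results used in the proofs}\label{s:lemmas}

We use the following standard facts. A complete metric admits cutoff functions $0\le\xi\le1$ that equal $1$ on a given compact set and have $\sup|d\xi|$ arbitrarily small. For an $(n,q)$-form $u$, the density $|u|^2_\omega dV_\omega$ decreases when $\omega$ increases, and it is independent of $\omega$ if $q=0$. Nakano semipositivity of $\theta$ implies $[\theta,\Lambda_\omega]\ge0$ on $(n,q)$-forms for $q\ge1$. For these, see \cite{D82}. Also, $\I(\varphi)$ is coherent, and its sections are closed under locally uniform convergence.

For a real function $\sigma$, let $\iota_\sigma$ be the pointwise adjoint of $\db\sigma\wedge\bullet$. The next lemma is the usual twisted Bochner--Kodaira inequality (cf.\ \cite{OT,B96}).

\begin{lem}\label{l:BK}
Let $\omega$ be K\"ahler, $h'$ a smooth metric on $E$, and $0\le\sigma\in C^\infty_c(X)$. For every $E$-valued $(n,q)$-form $g$ of class $W^{1,2}_{\rm loc}$ with $q\ge1$,
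\begin{multline*}
\int\Big(\sigma|\db g|^2+\sigma|\db^*g|^2-2\re\langle\db^*g,\iota_\sigma g\rangle\Big)dV_\omega\\
\ge\int\big\langle[\sigma\sqrt{-1}\Theta_{h'}-\ddb\sigma,\Lambda_\omega]g,g\big\rangle dV_\omega .
\end{multline*}
\end{lem}

\begin{proof}
We may assume that $g$ is smooth with compact support. Apply the Bochner--Kodaira--Nakano inequality to the metric $(\sigma+\eps)h'$. The terms $|\iota_\sigma g|^2/(\sigma+\eps)$ on the two sides cancel, and we let $\eps\to0$.
\end{proof}

\begin{lem}\label{l:circles}
Let $u\not\equiv-\infty$ be psh near the closure of the unit ball $B\subset\mathbb C^n$. There are constants $N,C$ such that
\[
\sup_{|z|<1/4}|g|^2\le C\int_{B\cap\{u>-N\}}|g|^2dV\qquad\text{for all }g\in\mathcal O(B).
\]
\end{lem}

\begin{proof}
We may assume $u\le0$. If $u_1\le0$ is subharmonic on the unit disc, then
\[
\int_{1/4}^{1/2}\sup_{|z|=r}|u_1|\,dr\le C\int_{1/4<|z|<1/2}|u_1|\,dV .
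\]
Indeed, by the Riesz decomposition it suffices to check this for harmonic functions, where it is Harnack's inequality, and for the Green function with pole $z'$, where both sides are comparable to $1-|z'|$.

For $|y|<1/4$, apply this on the discs of radius $1/2$ centered at $y$ and integrate over their directions. We find that the integral of $z\mapsto\sup_\vartheta|u(y+e^{i\vartheta}z)|$ over the shell $\{1/8<|z|<1/4\}$ is bounded independently of $y$. So for $N$ large and independent of $y$, this function is less than $N$ on a set $S_y$ filling at least half of the shell. Since $S_y$ is a union of circles, the mean value inequality gives $|g(y)|^2\operatorname{vol}(S_y)\le\int_{y+S_y}|g|^2dV$.
\end{proof}

The remaining two lemmas are needed only for the corollaries. In both, $\psi$ has neat analytic singularities and is log canonical along $Y$.

\begin{lem}\label{l:open}
The sheaf $\I(\psi)$ is the ideal sheaf of the reduced variety $Y$ \cite{D16}. Let $V\subset\subset X$ be open. Then $\I((1+\eta)\psi)=\I(\psi)$ on $V$ for some $\eta>0$. If $f$ is holomorphic on $Y^0$ and $\int_{Y^0}|f|^2_{\omega,h}dV_\omega[\psi]<+\infty$, then
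$\int_{Y^0\cap V}|f|^2_{\omega,h}e^{-\beta\phi}dV_\omega[\psi]<+\infty$ for some $\beta>0$.
\end{lem}

The last two assertions are consequences of strong openness \cite{GZ2}. The second of them is proved in \cite[Section 4, Step 1, Part II]{ZZ20} for line bundles, and it applies to each local component of $f$.

\begin{lem}[{\cite[Theorem 1.1]{ZZ20} on a ball}]\label{l:local}
Let $B$ be a coordinate ball, and let $\phi_1$ be quasi-psh with $\phi_1+\psi$ and $\phi_1+2\psi$ psh on $B$. Let $R\in\mathfrak R_{\alpha_0,\alpha_1}$, with $\sup_B\psi<\alpha_0$ and $\chi_H\ge1$, where $H$ is given by \eqref{e:mH}. Then every $f\in\mathcal O(Y^0\cap B)$ extends to some $F\in\mathcal O(B)$ with
\[
\int_B\frac{|F|^2e^{-\phi_1-\psi}}{R(\psi)}dV\le C_H\int_{Y^0\cap B}|f|^2e^{-\phi_1}dV[\psi],
\]
provided that the right-hand side is finite.
\end{lem}

\section{Key propositions used to deal with the lack of pseudoconvexity}\label{s:key}

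In this section $\omega$ is a complete K\"ahler metric and $\chi\ge0$ is continuous and nonincreasing. We assume that $(\mathrm C_\chi)$ holds with $\Theta-k\omega$ in place of $\Theta$, for a constant $k\ge0$. Fix $\zeta\in C^\infty(I)$ vanishing near $-\infty$, and put
\[
w=e^{-\varphi-\zeta(\psi)} .
\]
Pointwise norms are taken with respect to $\omega$ and $h_0$. An integral written without a measure is taken over $X$ against $w\,dV_\omega$, and $(\cdot,\cdot)$ is the corresponding inner product. Inside integrals, functions on $I$ are understood to be composed with $\psi$.

The weight $w$ is locally bounded below, and it is locally integrable outside $V(\I(\varphi))$. Hence the maximal operator $\db$ on $E$-valued $(n,\bullet)$-forms in $L^2(w)$ is closed and densely defined. Let $\db^*$ be its Hilbert adjoint, and let $\D^q=\Dom\db\cap\Dom\db^*$ in degree $(n,q)$. Since $\psi\in W^{1,1}_{\rm loc}$, the operator $\kappa=\iota_\psi$ is defined almost everywhere.

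For $T\in C^\infty(I)$ put
\[
a_T=T\zeta'-T',\qquad c_T=T\zeta''-T''.
\]
We call $T$ a \emph{twist} if it is constant near $-\infty$, lies between two positive constants, and satisfies, for some $C>0$,
\begin{equation}\label{e:twist}
a_T\ge0,\qquad \chi a_T\le T,\qquad (T')^2\le Cc_T .
\end{equation}

\begin{prop}\label{p:basic}
Let $T$ be a twist, $q\ge1$ and $g\in\D^q$.
\begin{enumerate}
\item[(a)] We have $\int c_T|\kappa g|^2<+\infty$ and
\[
\int c_T|\kappa g|^2+k\int T|g|^2\le\int T\big(|\db g|^2+|\db^*g|^2\big)-2\re\int T'\langle\db^*g,\kappa g\rangle .
\]
\item[(b)] Let $\theta\in C^\infty(I)$ be bounded and vanish near $-\infty$, with $(\theta')^2\le Cc_T$. Let $u$ be a compactly supported $(n,q-1)$-form with $u,\db u\in L^2(e^{-\phi})$. Then
\[
(\theta u,\db^*g)=(\theta\,\db u,g)+(\theta'u,\kappa g).
\]
\item[(c)] $Tg\in\Dom\db^*$ and $\db^*(Tg)=T\db^*g-T'\kappa g$.
\end{enumerate}
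\end{prop}

\begin{proof}
\textbf{Step 1: local regularization of the weights.}
Let $U$ be a small coordinate ball. Choose $t_0\in I$ with $a_T=0$ on $(-\infty,t_0]$. Let $\rho_\nu$ be radial mollifiers of radius $r_\nu\to0$, and let $\eps_\nu\to0$ bound the oscillation of $\max\{\alpha,t_0\}$ on the balls $B(x,r_\nu)$, $x\in U$. Put
\[
\varphi_\nu=\varphi*\rho_\nu,\qquad\psi_\nu=\psi*\rho_\nu-\eps_\nu,\qquad w_\nu=e^{-\varphi_\nu-\zeta(\psi_\nu)} .
\]
Then $\psi_\nu\to\psi$, $d\psi_\nu\to d\psi$ and $w_\nu\to w$ almost everywhere. Since $\varphi$ and $\phi$ are quasi-psh, on $U$ we have
\begin{equation}\label{e:dom}
C^{-1}\le w_\nu\le Cw,\qquad w_\nu\le Ce^{-\psi_\nu-\phi}.
\end{equation}

Fix $x\in U$ and let $s=\psi_\nu(x)$. If $s\le t_0$, then $a_T(s)=0$. Otherwise $\alpha\ge s$ on $B(x,r_\nu)$, so that $\chi(\alpha)a_T(s)\le T(s)$ there. In both cases
\[
T(s)(\Theta-k\omega)+a_T(s)\ddb\psi\ge0\quad\text{on }B(x,r_\nu).
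\]
Convolve this in a smooth orthonormal frame of $E$ and evaluate at $x$. We obtain, uniformly on $U$,
\begin{equation}\label{e:curv}
T(\psi_\nu)\big(\sqrt{-1}\Theta_{h_0}+\ddb\varphi_\nu\big)+a_T(\psi_\nu)\ddb\psi_\nu\ge(k-o(1))T(\psi_\nu)\omega .
\end{equation}

\textbf{Step 2: local approximation of $g$.}
Steps 2 and 3 concern the behavior of $g$ on a smaller ball $U'\subset\subset U$. After multiplying by a cutoff equal to $1$ on $U'$, we may therefore assume that $\supp g\subset U$. Let $\Phi=\db^*g$. In $L^2(U,w_\nu)\oplus L^2(U,w_\nu)$, let $(u_\nu,\db u_\nu)$ be the orthogonal projection of the pair $(\Phi,-g)$ onto the graph of $\db$. Put $g_\nu=g+\db u_\nu$ and $\Phi_\nu=\Phi-u_\nu$. With a subscript $\nu$ referring to $L^2(U,w_\nu)$, we have
\[
\db g_\nu=\db g,\qquad\db^*_\nu g_\nu=\Phi_\nu .
\]
In particular $g_\nu\in W^{1,2}_{\rm loc}(U)$ by ellipticity. Moreover
\begin{equation}\label{e:proj}
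\|u_\nu\|_\nu^2+\|\db u_\nu\|^2_\nu=(u_\nu,\Phi)_\nu-(\db u_\nu,g)_\nu ,
\end{equation}
so the left-hand side is bounded.

Along a subsequence, $w_\nu^{1/2}u_\nu$ and $w_\nu^{1/2}\db u_\nu$ converge weakly in $L^2(U)$, say to $w^{1/2}u$ and $w^{1/2}u'$. As $w_\nu^{-1/2}\to w^{-1/2}$ boundedly, we get $u'=\db u$. By \eqref{e:dom} and dominated convergence, the right-hand side of \eqref{e:proj} tends to $(u,\Phi)-(\db u,g)=0$. Therefore
\begin{equation}\label{e:strong}
w_\nu^{1/2}g_\nu\to w^{1/2}g,\qquad w_\nu^{1/2}\Phi_\nu\to w^{1/2}\Phi\quad\text{strongly in }L^2(U).
\end{equation}
Passing to a further subsequence, $\iota_{\psi_\nu}g_\nu\to\kappa g$ almost everywhere.

\textbf{Step 3: a localized inequality, and the proof of (b).}
Let $0\le\xi\in C_c^\infty(U')$. Consider the inequality
\begin{multline}\label{e:loc}
\int\xi\Big(T|\db g|^2+T|\Phi|^2-2T'\re\langle\Phi,\kappa g\rangle-c_T|\kappa g|^2-kT|g|^2\Big)\\
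\ge\int\Big(2T\re\langle\Phi,\iota_\xi g\rangle-2T'\re\langle\iota_\xi g,\kappa g\rangle-T\langle[\ddb\xi,\Lambda_\omega]g,g\rangle\Big).
\end{multline}
Apply Lemma \ref{l:BK} with $h'=h_0w_\nu$ and $\sigma=\xi T(\psi_\nu)$, and use \eqref{e:curv}. This gives \eqref{e:loc} for $g_\nu,\Phi_\nu,\psi_\nu,w_\nu$, with $k-o(1)$ in place of $k$.

First take $\xi=\xi_0^2$. Since $(T')^2\le Cc_T$, the Cauchy--Schwarz inequality shows that $(c_T(\psi_\nu)w_\nu)^{1/2}\iota_{\psi_\nu}g_\nu$ is bounded in $L^2_{\rm loc}(U')$. By Fatou's lemma, $c_T|\kappa g|^2w$ is locally integrable. A sequence that is bounded in $L^2$ and converges almost everywhere converges weakly to its pointwise limit. Hence
\begin{equation}\label{e:weak}
w_\nu^{1/2}\theta'(\psi_\nu)\iota_{\psi_\nu}g_\nu\rightharpoonup w^{1/2}\theta'(\psi)\kappa g\quad\text{in }L^2_{\rm loc}(U')
\end{equation}
whenever $(\theta')^2\le Cc_T$, and in particular for $\theta=T$. Now \eqref{e:strong}, \eqref{e:weak} and Fatou's lemma yield \eqref{e:loc} itself.

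To prove (b), we may assume $\supp u\subset U'$. The identity holds at level $\nu$ because $\psi_\nu$ is smooth. Let $\tilde\theta$ be a bounded continuous function that vanishes near $-\infty$ and equals $1$ on $\supp\theta$. By the second bound in \eqref{e:dom}, the forms $w_\nu^{1/2}\tilde\theta(\psi_\nu)u$ and $w_\nu^{1/2}\tilde\theta(\psi_\nu)\db u$ converge strongly in $L^2$. So \eqref{e:strong} and \eqref{e:weak} allow us to pass to the limit.

\textbf{Step 4: the proof of (a) and (c).}
Suppose first that $g$ has compact support. Sum \eqref{e:loc} over a partition of unity near $\supp g$. The right-hand sides add up to zero, since they are linear in the derivatives of $\xi$. This proves (a) for such $g$.

In general, apply this to $\xi_jg$, where the cutoffs satisfy $\xi_j\to1$ and $\sup|d\xi_j|\to0$. Then $\xi_jg\to g$ in the graph norms of $\db$ and $\db^*$. By \eqref{e:twist}, the integrals $\int c_T\xi_j^2|\kappa g|^2$ are bounded, and (a) follows in the limit.

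Finally, apply (b) with $\theta=T-T(-\infty)$. This gives $(\db u,Tg)=(u,T\db^*g-T'\kappa g)$ for compactly supported $u\in\Dom\db$. Such $u$ are dense in the graph norm by completeness, which proves (c).
\end{proof}

The next proposition makes a test form almost $\db$-closed, with control in an unbounded weight. It takes the place of a pseudoconvex exhaustion.

\begin{prop}\label{p:correct}
Let $T_t$ be twists, for the same $\zeta$, that increase to a function $\tau$ as $t\to-\infty$. Let $g\in\D^1$ satisfy $\int\tau|\db g|^2<+\infty$. For every $\eps>0$ there is $v\in\D^2$ such that $g'=g-\db^*v$ belongs to $\D^1$ and
\[
\db^*g'=\db^*g,\qquad\int\tau|\db g'|^2<\eps,\qquad\sup_t\int c_{T_t}|\kappa v|^2<+\infty .
\]
\end{prop}

\begin{proof}
Let $\delta>0$. By the Riesz representation theorem there is an $(n,2)$-form $v=v_\delta\in\Dom\db^*$ such that
\begin{equation}\label{e:res}
(\db^*v,\db^*u)+\delta(v,u)=(\db g,u)\qquad\text{for all }u\in\Dom\db^*.
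\end{equation}
This says that $\db^*v\in\Dom\db$ and $\db g'=\delta v$. In particular $\db v=0$. Since $(\db^*)^2=0$, we have $g'\in\D^1$ and $\db^*g'=\db^*g$.

Taking $u=v$ gives $\|\db^*v\|^2+\delta\|v\|^2=(g,\db^*v)$. Hence $\|\delta v\|^2\le\delta\|g\|^2/4$.

Next let $T=T_t$ and take $u=Tv$, which is allowed by Proposition \ref{p:basic}(c). We get
\[
\int T|\db^*v|^2-\re\int T'\langle\db^*v,\kappa v\rangle+\delta\int T|v|^2=\re\int T\langle\db g,v\rangle .
\]
By Proposition \ref{p:basic}(a), the first two terms add up to at least $\frac12\int c_T|\kappa v|^2$. Thus
\begin{equation}\label{e:agmon}
\frac\delta2\int c_T|\kappa v|^2+\int T|\delta v|^2\le\re\int T\langle\db g,\delta v\rangle .
\end{equation}
By the Cauchy--Schwarz inequality, both terms on the left are at most $\int\tau|\db g|^2$. This gives the last assertion, and shows that $\delta v_\delta$ is bounded in $L^2(\tau w)$. Letting $t\to-\infty$ in \eqref{e:agmon}, we obtain
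\[
\int\tau|\delta v_\delta|^2\le\re\int\tau\langle\db g,\delta v_\delta\rangle .
\]
As $\delta\to0$, the forms $\delta v_\delta$ tend to zero in $L^2(w)$, and hence weakly in $L^2(\tau w)$. So the right-hand side tends to zero, and it suffices to take $\delta$ small.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:main}

We prove a statement that will give both extension theorems. Let $R>0$ and $\chi\ge0$ be continuous on $I$. For functions $\lambda,\mu$ write
\[
P=\frac{\mu+\lambda'}2,\qquad Q=\frac{\mu-\lambda'}2 .
\]
An \emph{$(R,\chi)$-pair} on $J=[s_0,s_1]\subset I$ is a pair of positive smooth functions $\lambda,\mu$ on $J$ such that
\begin{equation}\label{e:pair}
\chi\mu<\lambda<R,\qquad\mu'>\frac{P^2}\lambda+\frac{Q^2}{R-\lambda}.
\end{equation}
Equivalently, $\lambda>\chi\mu$ and the matrix
\begin{equation}\label{e:matrix}
\mathcal M_r(\lambda,\mu)=\begin{pmatrix}\mu'&P&Q\\P&\lambda&0\\Q&0&rR-\lambda\end{pmatrix}
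\end{equation}
is positive definite for $r=1$.

\begin{prop}\label{p:ext}
Let $X$ be complete K\"ahler, and assume $(\mathrm C_\chi)$ with $\chi$ nonincreasing and $1$-Lipschitz. Let $\ell>0$. Suppose that for every $J$ and every $\ell'\in(0,\ell)$ there is an $(R,\chi)$-pair on $J$ with $\mu(s_0)>\ell'$. Then every $f\in H^0(X,\mathcal Q)$ with $\|f\|_\psi<+\infty$ has an extension $F$ with
\[
\int_X\frac{|F|^2e^{-\varphi}}{R(\psi)}\,dV_\omega\le\frac1\ell\|f\|^2_\psi .
\]
\end{prop}

\begin{proof}
Fix a complete K\"ahler metric $\omega$.

\textbf{Step 1: reduction to a dual estimate.}
Consider coordinate balls $U=\{|z|<1\}$ so small that, near $\overline U$, the bundle $E$ is trivial, $\varphi$ is the sum of a psh and a smooth function, and $f$ has a holomorphic representative $f_U$. Put
\[
\mathcal A_U=H^0\big(U,\mathcal O(K_X\otimes E)\otimes\I(\varphi)\big),\qquad S_{U,N}=\{|z|<\tfrac12\}\cap\{\psi>-N\}.
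\]
Let $\mathcal T_U$ be the space of $(n,0)$-forms $\Psi\in L^2(e^{-\varphi})$ that vanish outside some $S_{U,N}$ and are orthogonal to $\mathcal A_U$ for the weight $e^{-\varphi}$. For a finite sum $\Psi=\sum\Psi_i$ with $\Psi_i\in\mathcal T_{U_i}$, set
\[
L=\sum_i\int_X\langle f_{U_i},\Psi_i\rangle e^{-\varphi}dV_\omega,\qquad
\mathcal N=\int_XR(\psi)|\Psi|^2e^{-\varphi}dV_\omega .
\]
These integrals converge, since $e^{-\varphi}\le e^{N}e^{-\phi}$ on $S_{U,N}$. In Steps 2--4 we prove
\begin{equation}\label{e:dual}
|L|^2\le\ell^{-1}\|f\|_\psi^2\,\mathcal N .
\end{equation}

Assume this for now. Then $L$ depends only on $\Psi$. By the Hahn--Banach and Riesz theorems there is a measurable $(n,0)$-form $F$ that satisfies the required estimate and
\[
\int_X\langle F-f_U,\Psi\rangle e^{-\varphi}dV_\omega=0\qquad\text{for all }U\text{ and all }\Psi\in\mathcal T_U .
\]
So on each $S_{U,N}$, the form $F-f_U$ is a limit in $L^2(S_{U,N},e^{-\varphi})$ of elements of $\mathcal A_U$.

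On $U$ we have $\psi\ge\varphi-C$. By Lemma \ref{l:circles}, when $N$ is large the approximating sequence converges uniformly on $\{|z|<1/8\}$. Its limit $G_N$ is holomorphic, has germs in $\I(\varphi)$, and equals $F-f_U$ almost everywhere on $S_{U,N}\cap\{|z|<1/8\}$. For large $N$ the $G_N$ agree on a set of positive measure, so they coincide. Thus $F-f_U=G_N$ almost everywhere on $\{|z|<1/8\}$. Hence $F$ is holomorphic and extends $f$.

\textbf{Step 2: construction of the weight and the twists.}
Fix the $\Psi_i$, and choose $J=[s_0,s_1]$ such that they all vanish outside $\{\psi\in J\}$. Fix $\ell'<\ell$ and a pair on $J$ with $\mu(s_0)>\ell'$. Let $c_0=\mu'-P^2/\lambda>0$. We extend the pair to $I$, using a small parameter $\eps_0$. The functions prescribed below are chosen smooth and bounded independently of $\eps_0$.

To the left of $s_0$, extend $P$ and $c_0$ so that $P=0$ on $(-\infty,s_0-\eps_0]$, $c_0>0$, and $\int_{-\infty}^{s_0}c_0\,ds=O(\eps_0)$. Then solve
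\[
\lambda'=2P-\mu,\qquad\mu'=c_0+P^2/\lambda .
\]
For small $\eps_0$ we have $\mu>\ell'$. The inequality $\lambda>\chi\mu$ holds on $[s_0-\eps_0,s_0]$ by continuity. It persists further to the left, because there $(\lambda/\mu)'\le-1$ and $\chi$ is $1$-Lipschitz.

To the right of $s_1$, extend $Q$ and $c_0$ so that $Q=0$ beyond $s_1+\eps_0$, $c_0>0$ before $s_1+2\eps_0$, and $c_0=0$ from there on. Then solve
\[
\lambda'=\mu-2Q,\qquad\mu'=c_0+(\mu-Q)^2/\lambda .
\]
Beyond $s_1+2\eps_0$ the ratio $\lambda/\mu$ is constant. So the solution exists on all of $I$, and it satisfies $\mu>\ell'$ and $\lambda>\chi\mu$.

Define $\zeta(s)=\int_{-\infty}^sP/\lambda$ and $\tau=\lambda e^{-\zeta}$. Direct computation gives
\[
\tau'=-Qe^{-\zeta},\qquad a_\tau=\mu e^{-\zeta},\qquad c_\tau=c_0e^{-\zeta},
\]
and \eqref{e:pair} gives
\begin{equation}\label{e:R}
\tau+(\tau')^2/c_\tau\le Re^{-\zeta}\quad\text{on }J .
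\end{equation}

Fix $\eps>0$ and a smooth nondecreasing function $\theta$ with $\theta=0$ on $(-\infty,0]$, $\theta=1$ on $[1,+\infty)$, and $\theta'\le1+\eps$. Put $\theta_t(s)=\theta(s-t)$. For $t<s_0-\eps_0-1$, define $T_t$ by
\[
T_t'=\theta_t\tau',\qquad T_t=\tau\ \text{ on }[t+1,\alpha_0).
\]
On $(-\infty,t+1]$ we have $\zeta=0$ and $\tau'=-\mu$. It follows that
\[
\theta_t\tau\le T_t\le\tau,\qquad a_{T_t}=\theta_ta_\tau,\qquad c_{T_t}=\theta_tc_\tau+\theta_t'\mu .
\]
Also $T_t'$ is supported in $[t,s_1+\eps_0]$, where $c_\tau>0$. Hence the $T_t$ are twists, they increase to $\tau$, and $(\theta_t')^2\le Cc_{T_t}$.

From now on we use the notation of Section \ref{s:key} with this $\zeta$. Suppose that $g\in\D^1$ and that $\db^*g$ vanishes outside $\{\psi\in J\}$. On $\{\psi\in J\}$ we have
\[
2|\tau'|\,|\db^*g|\,|\kappa g|\le c_\tau|\kappa g|^2+(\tau')^2c_\tau^{-1}|\db^*g|^2 .
\]
So Proposition \ref{p:basic}(a) and \eqref{e:R} give
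\begin{equation}\label{e:trace}
\ell'\int\theta_t'|\kappa g|^2+k\int T_t|g|^2\le\int\tau|\db g|^2+\int Re^{-\zeta}|\db^*g|^2 .
\end{equation}
On $X$ we use this with $k=0$.

\textbf{Step 3: construction of compactly supported test forms.}
Put $\Phi_i=e^{\zeta(\psi)}\Psi_i$. We claim that there is $g_i\in\D^1$ with
\begin{equation}\label{e:test}
\supp g_i\subset\overline{U_i},\qquad\db^*g_i=\Phi_i,\qquad\int\tau|\db g_i|^2<+\infty .
\end{equation}

On $U=U_i$ let $r=1-|z|^2$ and $\rho=-2\log r$. For $0<\delta\le1$, the K\"ahler metric $\omega_\delta=\omega+\delta\ddb\rho$ is complete on $U$. There is $k>0$, independent of $\delta$, with $\ddb\rho\ge k\omega_\delta$. So Section \ref{s:key} and \eqref{e:trace} apply to $(U,\omega_\delta,h_0e^{-\rho})$ with this $k$.

For a fixed twist, Proposition \ref{p:basic}(a) and \eqref{e:twist} give $\|g\|\le C\|\db^*g\|$ for $\db$-closed $g\in\D^1$ on $U$. Since $(\ker\db)^\perp\subset\ker\db^*$, the range of $\db^*$ in degree $(n,0)$ is closed. It is therefore the orthogonal complement of the $L^2$ holomorphic sections, and it contains $e^\rho\Phi_i$. Thus there is a $\db$-closed form $G_\delta$ with $\db^*G_\delta=e^\rho\Phi_i$ on $U$. Letting $t\to-\infty$ in \eqref{e:trace}, we get
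\[
\int_U\tau|G_\delta|^2_{\omega_\delta}r^2w\,dV_{\omega_\delta}\le C,
\]
with $C$ independent of $\delta$.

Let $G$ be a weak limit, locally in $U$, along a sequence $\delta\to0$. Then $\db G=0$ and $\int_U\tau|G|^2r^2w\,dV_\omega\le C$. For every $(n,0)$-form $u\in\Dom\db$ on $X$,
\[
\int_U\langle\db u,G_\delta\rangle_{\omega_\delta}r^2w\,dV_{\omega_\delta}=(u,\Phi_i).
\]
Since $|\db u|^2_{\omega_\delta}dV_{\omega_\delta}\le|\db u|^2_\omega dV_\omega$, the contribution of a thin collar of $\partial U$ is small uniformly in $\delta$. So the identity passes to the limit. This shows that $g_i=r^2G$, extended by zero, satisfies $\db^*g_i=\Phi_i$ on $X$.

On $U$ we have $\db g_i=2r\,\db r\wedge G\in L^2(\tau w)$. No boundary term appears: cutting off in $\{r<\eta\}$ produces an error whose squared norm is at most $C\int_{\{r<\eta\}}r^2|G|^2w\,dV_\omega$, and this tends to $0$ with $\eta$. This proves \eqref{e:test}.

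Put $g=\sum g_i$ and $\Phi=\sum\Phi_i$. Near $\overline{U_i}$, both $\tilde f-f_{U_i}$ and its derivative $\db\tilde f$ belong to $L^2(w)$. Hence $(\tilde f-f_{U_i},\Phi_i)=(\db\tilde f,g_i)$, and so
\begin{equation}\label{e:L}
L=(\tilde f,\Phi)-(\db\tilde f,g),\qquad\mathcal N=\int Re^{-\zeta}|\Phi|^2 .
\end{equation}

\textbf{Step 4: the residue formula and the proof of \eqref{e:dual}.}
Let $v$ and $g'=g-\db^*v$ be given by Proposition \ref{p:correct}. By \eqref{e:trace} and the inequality $c_{T_t}\ge\ell'\theta_t'$,
\begin{equation}\label{e:two}
\int\theta_t'|\kappa g'|^2\le\frac{\mathcal N+\eps}{\ell'},\qquad\int\theta_t'|\kappa v|^2\le C_v^2,
\end{equation}
where $C_v$ does not depend on $t$.

Let $\xi$ be a cutoff equal to $1$ near $\supp g$. Apply Proposition \ref{p:basic}(b) to $\xi\tilde f$ and $g'$, and then to $\db\xi\wedge\tilde f$ and $v$. This gives
\begin{align*}
(\theta_t'\xi\tilde f,\kappa g')&=(\tilde f,\Phi)-(\theta_t\db\tilde f,g)+(\theta_t\xi\db\tilde f,\db^*v)+(\theta_t\db\xi\wedge\tilde f,\db^*v),\\
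(\theta_t'\db\xi\wedge\tilde f,\kappa v)&=(\theta_t\db\xi\wedge\db\tilde f,v)+(\theta_t\db\xi\wedge\tilde f,\db^*v).
\end{align*}
Subtract the second identity from the first and let $t\to-\infty$. Since $\db\tilde f\in L^2_{\rm loc}(w)$, dominated convergence applies. Moreover $(\xi\db\tilde f,\db^*v)=(\db\xi\wedge\db\tilde f,v)$. By \eqref{e:L} we obtain
\[
L=\lim_{t\to-\infty}\Big[(\theta_t'\xi\tilde f,\kappa g')-(\theta_t'\db\xi\wedge\tilde f,\kappa v)\Big].
\]

On $\{t<\psi<t+1\}$ we have $w=e^{-\varphi}$. Use the Cauchy--Schwarz inequality and \eqref{e:two}, along a sequence of $t$ realizing the lower limit in the definition of $\|f\|_\psi$ for $K=\supp\xi$. We find
\[
|L|\le\sqrt{1+\eps}\;\|f\|_\psi\Big(\sqrt{(\mathcal N+\eps)/\ell'}+C_v\sup|\db\xi|\Big).
\]
The constant $C_v$ does not depend on $\xi$, and $\sup|\db\xi|$ can be made arbitrarily small by completeness. So the last term can be dropped. Letting $\eps\to0$ and $\ell'\to\ell$ proves \eqref{e:dual}.
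\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Put $R=1/H''$, $m=-H'$ and $\chi=\chi_H$. Then $\chi'=-1+HH''/m^2\in(-1,0]$. The $C^1$ functions $\lambda=H/m^2$ and $\mu=1/m$ correspond to the solution of the system of ODEs in \cite{GZ}. They satisfy
\[
\chi\mu=\lambda\le R,\qquad P=\frac\lambda{Rm},\qquad Q=\frac{R-\lambda}{Rm},\qquad\mu'=\frac1{Rm^2}.
\]
Hence $\mathcal M_1(\lambda,\mu)$ is positive semidefinite, and $\mu\ge1/C_H$.

On a given interval $J$, the functions $\eps(A-s)$ and $\eps(1+s/A)$ form an $(R,\chi)$-pair if we first take $A$ large and then $\eps$ small. The matrix $\mathcal M_1$ is affine in $(\lambda,\mu)$. So a convex combination of the two pairs, with a small positive weight on the second, satisfies the strict inequalities. After $C^1$ approximation by smooth functions, we obtain $(R,\chi)$-pairs with $\mu(s_0)>\ell'$ for any $\ell'<1/C_H$. Proposition \ref{p:ext} now applies with $\ell=1/C_H$.
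\end{proof}

\section{Proof of Theorem \ref{t:best}}\label{s:best}

\textbf{Step 1: existence of pairs, and the proof of (1).}
By Proposition \ref{p:ext}, it suffices to find, for each $J$ and each $\ell'\in(0,\En)$, an $(R,\alpha_1)$-pair on $J$ with $\mu(s_0)=\ell'$. Suppose that there is none.

Consider the real vector space of all $\big(\mathcal M_r(\lambda,\mu),\,\lambda-\alpha_1\mu\big)$, where $\lambda,\mu\in C^\infty(J)$ and $r=\mu(s_0)/\ell'$. It misses the open cone of pairs consisting of a continuous positive definite matrix function and a continuous positive function. Indeed, an element of this cone has $r>0$ and can be rescaled to $r=1$.

By the Hahn--Banach theorem, the space is annihilated by a nonzero pair $(M,\nu)$, where $M$ is a positive semidefinite matrix of measures on $J$ and $\nu$ is a positive measure on $J$. Write
\[
y_0=M_{11},\quad q=M_{12},\quad p=M_{13},\quad b=M_{22},\quad e=M_{33}.
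\]
Varying $\lambda$ and $\mu$ separately gives, as distributions on $\mathbb R$,
\[
(p-q)'=e-b-\nu,\qquad y_0'=p+q-\alpha_1\nu+A\delta_{s_0},\qquad A=\frac1{\ell'}\int R\,de .
\]
If $A=0$, then $e=0$. Integrating the first equation gives $b=\nu=0$, so $p=q=0$ and then $y_0=0$. This is impossible, so we may normalize $A=1$.

Add Lebesgue measure on $(-\infty,s_0)$ to $y_0$, mollify all the measures, and then add a constant $\eps>0$ to the first one. We obtain smooth functions $y>0$, $p$, $q$, $b\ge0$, $e\ge0$, $\nu\ge0$ of $t\in\mathbb R$ with
\begin{equation}\label{e:sys}
y'=p+q-\alpha_1\nu,\quad(p-q)'=e-b-\nu,\quad p^2\le ye,\quad q^2\le yb,
\end{equation}
and with $\int Re\,dt$ as close to $\ell'$ as we wish. Near $-\infty$ we have $y=1+\eps$. For a fixed $s_2\in(s_1,\alpha_0)$ we have $y=\eps$ on $[s_2,+\infty)$, and the other functions have compact support in $(-\infty,s_2)$.

Define positive functions $k,W$, both equal to $1$ near $-\infty$, and a function $\gamma$ by
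\[
\frac{k'}k=-\frac{\alpha_1\nu}y,\qquad\frac{W'}W=\frac{q-p}y,\qquad\gamma=\sqrt{\frac y{kW}} .
\]
Then $\gamma'/\gamma=p/y$. Introduce a new variable $x\in\mathbb R$ by $dt/dx=k$, with $x=t$ near $-\infty$. Let $u,v$ be the convex functions of $x$, vanishing near $-\infty$, with
\[
v_{xx}=\frac{k^2\nu}y,\qquad u_{xx}=k^2\Big(\frac ey-\frac{p^2}{y^2}\Big).
\]
Since $t_{xx}=-\alpha_1v_{xx}$, we have $t=x-\alpha_1v$. By \eqref{e:sys},
\[
(v-\log W)_{xx}=k^2\Big(\frac{e-b}y-\frac{p^2-q^2}{y^2}\Big)\le u_{xx},
\]
so $e^{v-u}\le W$. Consequently
\[
e^{v-u}\big(\gamma_x^2+u_{xx}\gamma^2\big)\,dx\le W\gamma^2k^2\frac ey\,dx=e\,dt .
\]

For $t\ge s_2$, the function $\gamma$ is constant and $u_{xx}=0$. Multiply $\gamma$ by a fixed cutoff $\eta(t)$ that equals $1$ for $t\le s_2$ and vanishes before $\alpha_0$. This adds at most $\eps\int R(\eta')^2dt$ to the integral in \eqref{e:energy}. Dividing $\gamma$ by $\sqrt{1+\eps}$ then makes $(u,v,\gamma)$ admissible. We conclude that $\En\le\ell'$, a contradiction.

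\textbf{Step 2: examples on a disc, and the proof of (2).}
Let $(u,v,\gamma)$ be admissible in \eqref{e:energy}, and let $\En_1$ be the value of the integral. Choose $x_0<x_1<x_2$ such that $u=v=0$ and $\gamma=1$ on $(-\infty,x_0]$, and $x-\alpha_1v<\alpha_0$ on $(-\infty,x_2]$. Put $x=\log|z|^2$ and let $X$ be the disc $\{x<x_2\}$.

On $X$, the function $u(x)$ is the integral of $\log|1-z/z'|^2$ against the measure $u''dx\,d\vartheta/2\pi$ on the annulus $\{x_0\le x\le x_2\}$. Approximate this measure weakly by finite sums of masses $\nu_j\in(0,1)$ at distinct points $z_j$ of the annulus. We get functions
\[
u_N=\sum_j\nu_j\log|1-z/z_j|^2
\]
that are uniformly bounded above on $X$ and converge to $u$ in $L^1_{\rm loc}$, and in $C^1_{\rm loc}$ on $\{x<x_0\}$. Take $E$ trivial and
\[
\psi=x-\alpha_1v,\qquad\phi=(1+\alpha_1)v+\sum_j(1-\nu_j)\log|1-z/z_j|^2 .
\]
The functions $\phi$, $\varphi=\phi+\psi$ and $\alpha_1\varphi+\psi$ are subharmonic. So $(\mathrm C_\chi)$ holds with $\chi\equiv\alpha_1$ and $\alpha=\psi$. Also $\I(\phi)=\mathcal O_X$, and $\I(\varphi)$ is the ideal of the origin. Let $f$ be the class of $dz$. Normalizing $|dz|^2dV_\omega$ to be Lebesgue measure $dV$, we have $\|f\|^2_\psi=\pi$.

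Any extension of $f$ has the form $F=g\prod_j(1-z/z_j)\,dz$, where $g(0)=1$ and $g$ has at most simple poles at the $z_j$. With $\mathcal K=R(\psi)e^v$, the left-hand side of \eqref{e:est} is
\[
\|F\|^2=\int_X\frac{|g|^2e^{u_N}}{|z|^2\mathcal K}\,dV .
\]
Let $\eta$ be smooth, zero near $z=0$, and equal to $1$ on $\{x\ge x_0-1\}$. Put $\Gamma=1+\eta(\gamma e^{u_N-u}-1)$. This function has compact support in $X$, equals $1$ near $0$, and is $O(|z-z_j|^{2\nu_j})$ at $z_j$. So the poles of $g$ contribute nothing to the Cauchy--Pompeiu formula, and $\pi=-\int g\,\Gamma_{\bar z}\,z^{-1}dV$. Hence
\begin{equation}\label{e:CS}
\pi^2\le\|F\|^2\int_X|\Gamma_{\bar z}|^2e^{-u_N}\mathcal K\,dV .
\end{equation}

On $\{x<x_0\}$, $\Gamma$ tends to $1$ in $C^1_{\rm loc}$. On $\{x>x_0-1\}$ write $\Gamma=\beta e^{u_N}$ with $\beta=\gamma e^{-u}$. Since $e^{u_N}$ vanishes at the $z_j$ and $u_N$ is harmonic elsewhere, we have $e^{u_N}|(u_N)_z|^2=(e^{u_N})_{z\bar z}$ as distributions. Therefore
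\[
|\Gamma_{\bar z}|^2e^{-u_N}=|\beta_{\bar z}|^2e^{u_N}+2\beta\re\big(\beta_z(e^{u_N})_{\bar z}\big)+\beta^2(e^{u_N})_{z\bar z}.
\]
The subharmonic functions $e^{u_N}$ converge to $e^u$ in $L^1_{\rm loc}$. So their gradients converge in $L^1_{\rm loc}$, and their Laplacians converge weakly as measures. The right-hand side thus converges weakly to $e^{-u}\big((\gamma')^2+u''\gamma^2\big)/|z|^2$, and the integral in \eqref{e:CS} tends to $\pi\En_1$.

Hence every extension satisfies $\|F\|^2\ge\|f\|_\psi^2/(\En_1+o(1))$ as $N\to\infty$. Taking the infimum over $(u,v,\gamma)$ proves (2).

\textbf{Step 3: the proof of (3).}
Let $C=m(-\infty)$. Define $c=1/R$ on $I$. On $[\alpha_0,+\infty)$, let $c(x)=e^{-(x-\alpha_0)/\alpha_1}/R(\alpha_0)$ if $\alpha_1>0$, and $c=0$ otherwise. Then for $t\in I$,
\[
m(t)=\int_t^\infty c\,dx,\qquad H(t)=\int_t^\infty(x-t)c\,dx .
\]
We claim that for every admissible $u$ with $u''$ compactly supported in $I$,
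\begin{equation}\label{e:var}
C^2\En\le\int_{\mathbb R}e^{-u}\big(c+u''Rm^2\big)dx .
\end{equation}
To see this, define $c_*$, $m_*$, $C_*$ as above with some $x_*<\alpha_0$ in place of $\alpha_0$. In \eqref{e:energy} take $v=(x-x_*)_+/\alpha_1$ (or $v=0$ if $\alpha_1=0$) and $\gamma=\min\{1,(m_*-\eps)_+/(C_*-2\eps)\}$. Then let $\eps\to0$ and $x_*\to\alpha_0$.

The choice $u=0$ in \eqref{e:var} gives $1/\En\ge C$. Now replace $u$ by $\eps u$. The derivative of the right-hand side at $\eps=0^+$ is
\[
\int u''Rm^2\,dx-\int uc\,dx=\int u''(Rm^2-H)\,dx\in[-\infty,+\infty).
\]
If $H>Rm^2$ at some point, concentrating $u''$ near that point makes this derivative negative. Then $1/\En>C$.

Conversely, suppose $H\le Rm^2$ on $I$. Then $H\in\mathfrak H$ and $C_H=C$. Also $\chi_H\ge\alpha_1$: if $\alpha_1>0$, the function $\chi_H$ is nonincreasing with limit $\alpha_1$ at $\alpha_0$. So Theorem \ref{t:main} shows that the constant $C$ is valid, and (2) gives $1/\En\le C$. \qed

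\section{Proof of the corollaries}\label{s:cor}

\begin{proof}[Proof of Corollary \ref{c:lc}]
We lift $f$ to a section $\hat f$ of $\mathcal Q$ with $\|\hat f\|_\psi^2\le\int_{Y^0}|f|^2_{\omega,h}dV_\omega[\psi]$. This suffices, because sections of $\I(\varphi)\subset\I(\psi)$ vanish on $Y$. The argument is local. The use of a family of local extensions together with H\"older's inequality follows \cite{ZZ20}.

Fix a compact set $K$ and an open set $V$ with $K\subset V\subset\subset X$. Put $\mu_\beta=|f|^2_{\omega,h}e^{-\beta\phi}dV_\omega[\psi]$. By Lemma \ref{l:open}, choose $\beta_0,\eta\in(0,1]$ with $\mu_{\beta_0}(V)<+\infty$ and $\I((1+\eta)\psi)=\I(\psi)$ on $V$. Let $0<\beta\le\beta_0$ and $b=\beta\eta/8$.

\textbf{Step 1: construction of $\hat f$.}
Let $B'\subset\subset B\subset\subset V$ be small coordinate balls, and let $g$ be holomorphic on $B$ and vanish on $Y$. By the closed graph theorem, $\int_{B'}|g|^2e^{-(1+\eta)\psi}dV\le C\int_B|g|^2dV$. H\"older's inequality with exponents $1+\beta$ and $(1+\beta)/\beta$ then gives
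\begin{equation}\label{e:holder}
\int_{B'}|g|^2e^{-\varphi-3b\psi}dV\le C\int_B|g|^2e^{-(1+\beta)\phi-(1-b)\psi}dV .
\end{equation}

Call a local holomorphic extension $g$ of $f$ \emph{good} if, for some $\beta'>0$, the function $|g|^2e^{-(1+\beta')\phi-(1-b')\psi}$ is locally integrable for all $b'>0$. To construct one, apply Lemma \ref{l:local} to each component of $f$, with
\[
\phi_1=(1+\beta_0)\phi+A|z|^2,\qquad R(s)=(s-\alpha_0-1)^2,\qquad\alpha_1=1,
\]
where $A$ and the auxiliary number $\alpha_0$ are large. This gives a good extension $f_B$ on $B$, with $\beta'=\beta_0$. Good extensions have germs in $\I(\phi)$. By \eqref{e:holder}, two of them differ by a section with germs in $\I(\varphi)$. They therefore define a global section $\hat f$ of $\mathcal Q$. Let $\tilde f$ be a smooth representative of $\hat f$.

\textbf{Step 2: the norm of $\hat f$.}
Let $p(s)=be^{bs}/(1+e^{bs})^2$. For $t\le0$, the function $R(s)=1/p(s-t)$ belongs to $\mathfrak R_{+\infty,0}$. Indeed, here $H(s)=b^{-1}\log(1+e^{-b(s-t)})$, $C_H=1$ and $\chi_H\ge1/b$. Apply Lemma \ref{l:local} with $\phi_1=(1+\beta)\phi+A|z|^2$, in coordinates centered at the center of $B$ and in a frame of $E$ that is orthonormal there. We obtain extensions $f_t$ of $f$ to $B$ with
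\begin{equation}\label{e:ft}
\int_B|f_t|^2_{\omega,h}e^{-\beta\phi-\psi}p(\psi-t)\,dV_\omega\le(1+\eps_B)\mu_\beta(B),
\end{equation}
where $\eps_B\to0$ as $B$ shrinks to its center.

On $B$ we have $p(\psi-t)\ge C^{-1}e^{b\psi+bt}$. So \eqref{e:holder} gives $\int_{B'}|f_t-f_B|^2e^{-\varphi-3b\psi}dV\le Ce^{-bt}$, and hence
\[
\int_{B'\cap\{\psi<t/2\}}|f_t-f_B|^2e^{-\varphi}dV\le Ce^{bt/2}\longrightarrow0\qquad(t\to-\infty).
\]
The corresponding integral of $\tilde f-f_B$ also tends to zero, since $\tilde f-f_B\in L^2_{\rm loc}(e^{-\varphi})$. Define the measures
\[
\nu_t=\mathbf 1_{\{\psi<t/2\}}\,p(\psi-t)\,|\tilde f|^2_{\omega,h}e^{-\psi}dV_\omega,
\]
and let $M=\sup_V\phi$. By \eqref{e:ft},
\[
\limsup_{t\to-\infty}\nu_t(B')\le(1+\eps_B)e^{\beta M}\mu_\beta(B).
\]
So every weak limit $\nu$ of the $\nu_t$ on $V$ satisfies $\nu(B)\le(1+\eps_B)e^{\beta M}\mu_\beta(B)$ for all small balls $B$. The differentiation theorem for Radon measures gives $\nu\le e^{\beta M}\mu_\beta$. Consequently $\limsup\nu_t(K)\le e^{\beta M}\mu_\beta(V)$.

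Let $S(s)=\int_{K\cap\{s<\psi<s+1\}}|\tilde f|^2_{\omega,h}e^{-\psi}dV_\omega$. Since $|p'|\le bp$, Fubini's theorem gives
\[
\int_{-\infty}^{t/2-1}p(s-t)S(s)\,ds\le e^b\nu_t(K).
\]
Moreover $\int_{-\infty}^{t/2-1}p(s-t)\,ds\to1$ as $t\to-\infty$. Hence $\liminf_{s\to-\infty}S(s)\le e^{b+\beta M}\mu_\beta(V)$. Let $\beta\to0$, using dominated convergence, and take the supremum over $K$. This gives the required bound on $\|\hat f\|_\psi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:Ohsawa}]
Write $z=(z',z'')\in\mathbb C^{n-k}\times\mathbb B^k$. Take $\psi=\alpha=k\log|z''|^2$, $\alpha_0=0$ and $H(t)=e^t-1-t$. Then $H''=e^t$ and $C_H=1$, and the condition $HH''\le(H')^2$ reduces to $e^t(1-t)\le1$. Condition $(\mathrm C_{\chi_H})$ holds because $\phi$ and $\psi$ are psh. Finally, $dV[\psi]$ is $\pi^k/k!$ times Lebesgue measure on $Y$. The result follows from Corollary \ref{c:lc}.
\end{proof}

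\end{document}
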